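\documentclass[a4paper]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\KK}{\mathfrak K}
\newcommand{\T}{\mathscr T}
\newcommand{\BB}{\mathcal B}
\newcommand{\Bc}{\overline B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{The phase transition for percolation of thick points of the log-correlated Gaussian field}
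\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the connectivity of the set of $\alpha$-thick points of the log-correlated Gaussian field on $\R^d$. For every $d\ge2$ there is a threshold $\alpha_c(d)$ such that this set is path-connected for $\alpha\le\alpha_c(d)$ and totally disconnected for $\alpha>\alpha_c(d)$. The threshold is positive exactly when $d\ge3$. As $d\to\infty$ it is asymptotic to $\sqrt{2d}$, the largest thickness that occurs at all. Ding, Gwynne and Zhuang (2024) found an unbounded path of $\alpha$-thick points when $d$ is large in terms of $\alpha$, and asked for the smallest dimension in which thick points can percolate. The answer is three. It follows that in every dimension $d\ge3$ the set-to-set distance exponent of the exponential metric (if it exists) is negative for large $\xi$.
\end{abstract}

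\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Thick points of the log-correlated Gaussian field}

Let $d\ge2$. The log-correlated Gaussian field $\phi$ on $\R^d$ is the centered Gaussian random distribution, defined modulo additive constants, such that
\begin{equation}\label{eq:cov}
\Var(\phi,f)=\iint f(x)f(y)\log\frac1{|x-y|}\,dx\,dy
\end{equation}
for Schwartz functions $f$ of integral zero; see~\cite{DRSV}. The constant may be fixed in any way. Take a smooth compactly supported $\rho$ of integral one, and put $\rho_n=2^{nd}\rho(2^n\cdot)$ and $\phi_n=\phi*\rho_n$. For $\alpha\in\R$, the set of $\alpha$-thick points is\footnote{In~\cite{DGZ} the denominator is $n\sqrt{\log2}$, so the set written $\T_\alpha$ there is $\T_{\alpha/\sqrt{\log 2}}$ here. The dimension formula quoted below refers to~\eqref{eq:thick}.}
\begin{equation}\label{eq:thick}
\T_\alpha:=\Big\{x\in\R^d:\liminf_{n\to\infty}\frac{\phi_n(x)}{n\log2}\ge\alpha\Big\}.
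\end{equation}
It does not depend on $\rho$~\cite{CH,DGZ,Amb}. It has Hausdorff dimension $d-\alpha^2/2$ for $0<\alpha\le\sqrt{2d}$ and is empty for $\alpha>\sqrt{2d}$~\cite{HMP,CH}.

For $d=2$, Aru, Papon and Powell~\cite{APP} showed that the thick points are totally disconnected whenever $\alpha>0$. Ding, Gwynne and Zhuang~\cite[Theorems 1.1 and 1.2]{DGZ} showed that for each $\alpha>0$ and all $d\ge C(\alpha)$, the set $\T_\alpha$ contains an unbounded path and a crossing of every box. Their $C(\alpha)$ is not explicit. The bound they record for the analogous result on the branching random walk allows $\alpha$ of order $\sqrt{\log d}$. Ganguly, Ginsburg and Jing~\cite{GGJ} recently obtained a directed variant of the accompanying result on fractal percolation, again in high dimensions. We know of no earlier result on the existence of thick paths in dimension three or four.

Our first result describes the connectivity of $\T_\alpha$ for all $d$ and all $\alpha$, including the critical value.

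\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $\alpha_c=\alpha_c(d)$ such that the following hold almost surely.
\begin{enumerate}[(1)]
\item For every path $\gamma:[0,1]\to\R^d$ and every $\eta>0$ there is a path $\widetilde\gamma$ with the same endpoints such that $\sup_s|\widetilde\gamma(s)-\gamma(s)|<\eta$ and $\widetilde\gamma((0,1))\subset\T_{\alpha_c}$. In particular, for every $\alpha\le\alpha_c$ the set $\T_\alpha$ is path-connected, contains an unbounded path, and contains a path in every box between any two opposite faces.
\item For every $\alpha>\alpha_c$, the set $\T_\alpha$ is totally disconnected.
\end{enumerate}
\end{theorem}

The next two results locate the threshold.

\begin{theorem}\label{thm:three}
We have $\alpha_c(2)=0$, and $\alpha_c(d)>0$ for every $d\ge3$.
\end{theorem}

\begin{theorem}\label{thm:high}
There is a universal constant $C$ such that for all $d\ge2$,
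\[
\sqrt{2d}-Cd^{1/4}\le\alpha_c(d)\le\sqrt{2(d-1)}.
\]
\end{theorem}

Thus the least dimension from which on $\T_\alpha$ contains an unbounded path is $(1+o(1))\alpha^2/2$ as $\alpha\to\infty$. To first order, this is the dimension needed for $\T_\alpha$ to be non-empty.

\begin{remark}
\begin{enumerate}
\item (Problems from~\cite{DGZ}) Problem 5.1 there asks for the least dimension in which some $\T_\alpha$ with $\alpha>0$ has a non-singleton component. It is $3$. Theorem~\ref{thm:main} shows that the thresholds for non-singleton and for unbounded components coincide, and that percolation occurs at the threshold (Problem 5.3). For $\alpha\le\alpha_c$ the set $\T_\alpha$ is a single unbounded component, which settles Problems 5.4 and 5.5.
\item (What is not new, and what is left open) The case $d=2$, $\alpha>0$ is due to~\cite{APP}, and the upper bound in Theorem~\ref{thm:high} was observed in~\cite[Section 5]{DGZ}. We include short proofs of both. Problem 5.2 of~\cite{DGZ} asks for the value of $\alpha_c(d)$. We answer it only asymptotically, and do not find $\alpha_c(d)$ for any fixed $d\ge3$.
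\end{enumerate}
\end{remark}

\subsection{The exponential metric}

For $\xi>0$ and sets $K_1,K_2$, let $D_n(K_1,K_2)$ be the infimum of $\int_Pe^{\xi\phi_n(x)}|dx|$ over piecewise smooth paths $P$ from $K_1$ to $K_2$. The set-to-set distance exponent $\widetilde Q(\xi)$, if it exists, is defined by the requirement that the median of $D_n(K_1,K_2)$ be $2^{-(1-\xi\widetilde Q)n+o(n)}$. It is positive for $d=2$, and by~\cite[Theorem 1.7]{DGZ} it is negative when $d$ and $\xi$ are large. The change of sign already happens in dimension three.

\begin{corollary}\label{cor:metric}
Let $d\ge2$ and $\xi,\epsilon>0$, and let $K_1,K_2$ be disjoint compact sets with non-empty interiors. With probability tending to $1$,
\[
2^{-(1+\xi\alpha_c+\epsilon)n}\le D_n(K_1,K_2)\le2^{(d-1-\xi\alpha_c+\epsilon)n}.
\]
Hence $-\alpha_c\le\widetilde Q(\xi)\le-\alpha_c+d/\xi$ whenever $\widetilde Q(\xi)$ exists. In particular $\widetilde Q(\xi)<0$ if $d\ge3$ and $\xi>d/\alpha_c$.
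\end{corollary}

The approximation used to define $D_n$ in~\cite{DGZ} differs from $\phi_n$ by $o(n)$ on compact sets~\cite[Lemmas 4.1 and 4.2]{DGZ}, so the proof applies to it as well.

\subsection{Overview of the proof}

The proof in~\cite{DGZ} is a second moment computation over an explicit family of paths. We argue differently. Let $\beta$ be the linear growth rate of the largest height at which the field, regularized at scale $2^{-n}$, has a macroscopic crossing. In Section~\ref{sec:prelim} we show that $\T_\alpha$ is totally disconnected for $\alpha>\beta$.

The main difficulty in the converse is that crossings need not meet when $d\ge3$. Section~\ref{sec:glue} shows how to join them. A nearly optimal crossing has nearly constant growth rate across all intermediate scales. It passes close to some fixed pair of points with a probability that is exponentially small, but with a small exponent. Gaussian concentration makes such a connection very likely at a small cost in height, and similarity invariance moves it to every pair of points. Raising a small probability by concentration is an old device; see e.g.~\cite{Fri}. In Section~\ref{sec:paths} we iterate over scales while avoiding sparse defects, in the spirit of Chayes, Chayes and Durrett~\cite{CCD}. This proves Theorem~\ref{thm:main} with $\alpha_c=\beta$.

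In Section~\ref{sec:three} we prove Theorem~\ref{thm:three}. At every scale we delete the rare places where the noise is very negative. What remains still contains a separating sheet, as in three-dimensional fractal percolation~\cite{CCGS}. On this sheet the field exceeds a sign-symmetric field by a linear drift, and the symmetric field has a crossing at height zero by duality. Positive critical levels for $d\ge3$ were obtained by other methods for the discrete Gaussian free field~\cite{DPR} and for smooth Gaussian fields~\cite{DRRV}.

In Section~\ref{sec:high} we prove Theorem~\ref{thm:high}. We decrease the regularization scale in small steps, and at each step we move a whole path along the top eigenvectors of the Hessian. This adapts to paths the Hessian method that Subag~\cite{Sub} introduced for spherical spin glasses. The analogy between high-dimensional log-correlated potentials and spin glasses is discussed by Fyodorov and Bouchaud~\cite{FB}. Section~\ref{sec:open} contains some open problems.

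\subsection{Basic notations}

We write $|\cdot|$ for the Euclidean norm, and $B_r(x)$ and $\Bc_r(x)$ for open and closed balls. A path in $\R^d$ is a continuous map from an interval, and we often identify it with its image. A continuum is a compact connected set. A \emph{cube of level $l$} is a set $Q=2^{-l}(z+[0,1]^d)$ with $z\in\Z^d$ and $l\ge0$. We write $\ell(Q)=l$ for its level and $c_Q$ for its center, and $\lambda Q$ for the concentric cube dilated by $\lambda$. Its \emph{children} are the $2^d$ cubes of level $l+1$ that it contains.

Constants $c,C$ may change from line to line. They may depend on $d$, except in Section~\ref{subsec:step} and after. Unless stated otherwise, $o(n)$ stands for a deterministic sequence that does not depend on the points or levels under consideration.

\section{The white noise field and its crossing height}\label{sec:prelim}

In this section, we replace $\phi_n$ by a field with finite range of dependence, define the constant $\beta$, and prove that there is no percolation above $\beta$.

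\subsection{Preliminary estimates}

Fix a smooth radial function $\KK\ge0$ supported in $B_1(0)$, with $\KK(0)>0$ and $\int\KK^2=1$. Write $\KK_t=\KK(\cdot/t)$. Let $W$ be a white noise on $\R^d\times(0,\infty)$. For real $a\le b$, set
\[
h_{a,b}(x):=\frac1{\log2}\int_{2^{-b}}^{2^{-a}}\!\int_{\R^d}\KK_t(x-y)\,t^{-\frac{d+1}2}\,W(dy,dt),\qquad h_b:=h_{0,b}.
\]
We take a version that is jointly continuous and is smooth in $x$. Then $h_{a,b}+h_{b,c}=h_{a,c}$ and $\Var h_{a,b}(x)=(b-a)/\log2$. The following properties are immediate.
\begin{enumerate}[(W1)]
\item The variable $h_{a,b}(x)$ depends only on $W$ in $B_{2^{-a}}(x)\times(2^{-b},2^{-a})$. Adding a function $f\in L^2$ to $W$ changes it by at most $\sqrt{2(b-a)}$ times the $L^2$ norm of $f$ on this region.
\item If $\Psi$ is a similarity of $\R^d$ with ratio $2^{-\tau}$, then $(h_{a+\tau,b+\tau}(\Psi x))_{a,b,x}$ has the same law as $h$. So does $-h$.
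\end{enumerate}
A measurable function $F$ of $W$ is \emph{$L$-Lipschitz} if $|F(W+f)-F(W)|\le L\|f\|_2$ for all $f\in L^2$. The Gaussian concentration inequality~\cite[Section 4.5]{Bog} states that in this case
\begin{equation}\label{eq:conc}
\PP[F-\EE F\ge t]\le e^{-t^2/(2L^2)}\quad\text{and}\quad\PP[F-\EE F\le-t]\le e^{-t^2/(2L^2)}\qquad\text{for }t\ge0.
\end{equation}
We also use the inequalities of Dudley and Borell--TIS~\cite[Theorems 1.3.3 and 2.1.1]{AT}.

\begin{lemma}\label{lem:reg}
There is $C_1=C_1(d)$ such that for $n\ge2$ the following event $\mathcal R_n$ has probability at least $1-e^{-n}$. For all real $-n\le a\le b\le2n$ and all $x,y\in B_n(0)$,
\begin{align}
|h_{a,b}(x)|&\le C_1\sqrt{n(b-a+1)},\label{eq:R1}\\
|h_{a,b}(x)-h_{a,b}(y)|&\le C_1\sqrt{n\log n}\qquad\text{if }|x-y|\le n^32^{-b}.\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
Cover the parameter set by $e^{O(n)}$ cells in which $a\in[i,i+1]$, $b\in[j,j+1]$, and $x$ lies in a box of side $2^{-j}$. Rescale the box to unit size. On each cell the Gaussian processes $h_{a,b}(x)/\sqrt{b-a+1}$ and $2^{-b}\nabla h_{a,b}(x)$ then have bounded variances and uniformly $\frac12$-H\"older increments in $L^2$. By Dudley's inequality, the Borell--TIS inequality and a union bound, with probability at least $1-e^{-n}$ both are bounded by $C\sqrt n$ on all cells. This gives~\eqref{eq:R1}. For~\eqref{eq:R2}, let $b'=\max(a,b-3\log_2n)$. Apply the gradient bound to $h_{a,b'}$ and~\eqref{eq:R1} to $h_{b',b}$.
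\end{proof}

For Schwartz $f$ of integral zero, put $(\phi,f)=\int_0^\infty\!\int(\KK_t*f)(y)\,t^{-(d+1)/2}W(dy,dt)$. Let $\zeta$ be uniform on the sphere of radius $\sqrt d$ in $\R^d$, and write $\mathbf E$ for the average over $\zeta$. Plancherel's theorem gives
\begin{equation}\label{eq:spec}
\Var(\phi,f)=\int_0^\infty\mathbf E\Big|\int f(x)e^{ir\zeta\cdot x}dx\Big|^2\,\frac{dr}r.
\end{equation}
By Frullani's integral this equals~\eqref{eq:cov}. We use this realization of $\phi$ from now on. The next lemma is a variant of~\cite[Lemma 4.1]{DGZ} that allows the heat kernel as mollifier.

\begin{lemma}\label{lem:compare}
Let $\rho$ be any Schwartz function of integral one. Almost surely, for every $R>0$,
\[
\sup_{x\in B_R(0)}|\phi_n(x)-\phi_0(x)-(\log2)h_n(x)|=O(\sqrt n).
\]
Consequently $\T_\alpha=\{x:\liminf_nh_n(x)/n\ge\alpha\}$ for all $\alpha$.
\end{lemma}

\begin{proof}
The difference equals $U_n(x)-U_0(x)$, where
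\[
U_n(x)=\int_0^\infty\!\!\int\big(\KK_t*\rho_n-1_{t>2^{-n}}\KK_t\big)(x-y)\,t^{-\frac{d+1}2}W(dy,dt).
\]
The field $U_0$ is stationary. Its spectral density at $k$ is a constant times $\int_0^\infty|\widehat\KK(tk)|^2|\widehat\rho(k)-1_{t>1}|^2t^{d-1}dt$. This density has finite moments of all orders: for $t<1$ use the decay of $\widehat\rho$, and for $t>1$ use $|\widehat\rho(k)-1|\le C|k|$, which bounds the $k$-integral by $Ct^{-3}$. So $U_0$ is smooth. Since $U_n(2^{-n}\cdot)$ has the law of $U_0$, the claim follows from Borell--TIS, a union bound over $C2^{dn}$ boxes, and the Borel--Cantelli lemma.
\end{proof}

\subsection{The crossing height}

Define
\[
X_n:=\sup\Big\{\min_\Gamma h_n:\ \Gamma\subset\Bc_{1/10}(0)\text{ is a path of diameter at least }\tfrac1{20}\Big\},\qquad\beta:=\limsup_{n\to\infty}\frac{\EE X_n}n.
\]
Dudley's inequality gives $|\EE X_n|\le Cn$, so $\beta$ is finite. By (W1), $X_n$ is $\sqrt{2n}$-Lipschitz. We will show that $\alpha_c=\beta$.

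The next lemma says that no path grows faster than $\beta$ over any range of scales.

\begin{lemma}\label{lem:low}
There is a sequence $e_n=o(n)$ such that the following event $\mathcal L_n$ has probability tending to $1$. For all integers $0\le a\le b\le n$, every path in $B_n(0)$ of diameter at least $n2^{-a}$ contains a point $w$ with $h_{a,b}(w)\le\beta(b-a)+e_n$.
\end{lemma}

\begin{proof}
Let $e_n=n^{3/4}+\max_{0\le m\le n}(\EE X_m-\beta m)$. This is $o(n)$ by the definition of $\beta$. Fix $a$ and $b$. Call a point $z$ of the lattice $\frac{2^{-a}}{100\sqrt d}\Z^d$ \emph{high} if $\Bc_{2^{-a}/10}(z)$ contains a path of diameter at least $2^{-a}/20$ on which $h_{a,b}>\beta(b-a)+e_n$. By (W2) and~\eqref{eq:conc}, this has probability at most $e^{-\sqrt n/4}$.

Suppose that a path violates the claim. It contains a point $w_0$ and points at distance $3i2^{-a}$ from $w_0$ for $1\le i\le\lfloor n/6\rfloor$. The lattice points nearest to these $\lfloor n/6\rfloor$ points are high. They are more than $2.2\cdot2^{-a}$ apart, so by (W1) the events that they are high are independent. There are at most $(Cn2^n)^d(Cn)^{dn}$ possible choices of these lattice points. Therefore
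\[
\PP[\mathcal L_n^c]\le(n+1)^2(Cn2^n)^d(Cn)^{dn}e^{-\lfloor n/6\rfloor\sqrt n/4}\to0.\qedhere
\]
\end{proof}

Take $a=\lceil2\log_2n\rceil$ and bound $h_a$ by~\eqref{eq:R1}. We obtain that on $\mathcal R_n\cap\mathcal L_n$, for each integer $b\in[a,n]$,
\begin{equation}\label{eq:low}
\text{every path in $B_n(0)$ of diameter at least $1/n$ contains a point with $h_b\le\beta b+o(n)$.}
\end{equation}
The same holds for continua in place of paths, because connected open sets are path-connected. This gives the criterion we will use to bound $\beta$ from below.

\begin{lemma}\label{lem:criterion}
Let $\alpha\in\R$ and $c,R>0$. Suppose that for all large $n$, with probability at least $c$, there is a continuum in $B_R(0)$ of diameter at least $c$ on which $h_n\ge\alpha n$. Then $\beta\ge\alpha$.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:low} with $b=n$.
\end{proof}

\begin{proposition}\label{prop:sub}
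Almost surely, $\T_\alpha$ is totally disconnected for every $\alpha>\beta$.
\end{proposition}

\begin{proof}
Almost surely $\mathcal R_n\cap\mathcal L_n$ occurs for infinitely many $n$. Let $\beta<\alpha'<\alpha$. By~\eqref{eq:low}, the compact set
\[
A_k=\{x\in\Bc_k(0):h_n(x)\ge\alpha'n\text{ for all }n\ge k\}
\]
contains no continuum with more than one point. So it has topological dimension at most zero. A separable metric space that is a countable union of closed zero-dimensional subsets is zero-dimensional~\cite[Chapter II]{HW}. Hence $\bigcup_kA_k$ is totally disconnected, and it contains $\T_\alpha$.
\end{proof}

\section{Connecting two high points}\label{sec:glue}

In this section, we show that any two points at which $h_N$ is high can be connected through finer scales at which the field remains high.

It is convenient to treat all scales together. Let $\GG$ be the graph whose vertices are the cubes of all levels. Two cubes are adjacent if they have the same level and share a $(d-1)$-dimensional face, or if one is a child of the other. Set $C_2=60d$. The main result of the section is the following.

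\begin{proposition}\label{prop:glue}
Fix $\alpha<\alpha'<\beta$. There exist $\theta\in(0,\frac12)$ and an infinite set $\mathcal N\subset\mathbb N$ such that, with $N=\lfloor\theta n\rfloor$, the following statements hold with probability tending to $1$ as $n\to\infty$ in $\mathcal N$.
\begin{enumerate}[(i)]
\item Some $x\in\Bc_{1/10}(0)$ satisfies $h_N(x)\ge\alpha'N$.
\item Call $x\in\Bc_{2d}(0)$ a \emph{seed} if $h_{0,N}(x)\ge\alpha'N$ or $h_{1,N+1}(x)\ge\alpha'N$. Let $x,y$ be seeds with $|x-y|\ge\frac15$, and let $Q\ni x$ and $Q'\ni y$ be cubes of level $N$ or $N+1$. Then $Q$ and $Q'$ are joined by a path in $\GG$ each of whose vertices $V$ satisfies
\[
N\le\ell(V)\le n,\qquad|c_V|\le C_2,\qquad h_{\ell(V)}\ge\alpha\ell(V)\ \text{ on }\Bc_{n^22^{-\ell(V)}}(c_V).
\]
\item We have $|h_m|\le2C_1n$ on $\Bc_{C_2+2}(0)$ for all $0\le m\le n$.
\end{enumerate}
\end{proposition}

We take $\mathcal N$ to be a sequence along which $\EE X_n/n\to\beta$. Throughout the section $n\in\mathcal N$, and $\theta$ is fixed. The $o(n)$ terms may depend on $\theta$, but the constants $C$ do not.

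\subsection{The structure of an optimal crossing}

The quantity
\[
M(z):=\min_{l\in[N,n]\cap\Z}\big(h_{N,l}(z)-\beta(l-N)\big)
\]
measures how far the field at $z$ falls behind slope $\beta$ after level $N$.

\begin{definition}
A \emph{bridge} for $p,q\in\R^d$ consists of a path $\Gamma\subset\Bc_{1/10}(0)$ and points $z_1,\dots,z_n,z_1',\dots,z_n'\in\Gamma$ such that
\[
|z_i-p|,\ |z_i'-q|\le4n2^{-N},\qquad|z_i-z_j|,\ |z_i'-z_j'|\ge3\cdot2^{-N}\quad\text{for }i\ne j.
\]
\end{definition}

\begin{lemma}\label{lem:structure}
There is a sequence $\epsilon_n=o(n)$ such that the following holds with probability tending to $1$. There are $p,q\in2^{-N}\Z^d\cap B_{1/8}(0)$ with $|p-q|\ge\frac1{40}$ and a bridge for $p,q$ such that
\[
\min_\Gamma h_l\ge\beta l-\epsilon_n\ \text{ for all }l\in[N,n]\cap\Z,\qquad M(z_i),M(z_i')\ge-\epsilon_n\ \text{ for all }i.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:conc}, with probability tending to $1$ there is a path $\Gamma\subset\Bc_{1/10}(0)$ of diameter at least $\frac1{20}$ on which $h_n\ge\beta n-o(n)$. Assume also that $\mathcal R_n\cap\mathcal L_n$ occurs.

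Let $w\in\Gamma$ and $l\in[N,n]\cap\Z$. Follow $\Gamma$ from $w$ until it reaches distance $n2^{-l}$ from $w$. By Lemma~\ref{lem:low}, this subpath contains a point $w'$ with $h_{l,n}(w')\le\beta(n-l)+e_n$. Hence $h_l(w')\ge\beta l-o(n)$, and~\eqref{eq:R2} gives
\begin{equation}\label{eq:barrier}
h_l(w)\ge\beta l-o(n).
\end{equation}

Next, pick two points of $\Gamma$ at distance at least $\frac1{20}$. From each of them, follow $\Gamma$ up to distance $\frac1{100}$, and apply~\eqref{eq:low} with $b=N$ to this subpath. We get $x',y'\in\Gamma$ with $|x'-y'|\ge\frac3{100}$ and $h_N(x'),h_N(y')\le\beta N+o(n)$. Let $p,q$ be the points of $2^{-N}\Z^d$ nearest to $x',y'$. Choose $z_i,z_i'\in\Gamma$ with $|z_i-x'|=|z_i'-y'|=3i2^{-N}$. This is a bridge. By~\eqref{eq:R2}, $h_N(z_i)\le\beta N+o(n)$. Subtracting this from~\eqref{eq:barrier} gives $M(z_i)\ge-o(n)$, and the same argument applies to $z_i'$.
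\end{proof}

\subsection{Prescribing the endpoints}

\begin{lemma}\label{lem:boost}
For large $n$ there are deterministic $p,q\in B_{1/8}(0)$ with $|p-q|\ge\frac1{40}$ for which the following holds with probability at least $1-2^{-3dN}$. There are a path $\Gamma\subset\Bc_{1/10}(0)$ and points $z,z'\in\Gamma$ with $|z-p|,|z'-q|\le4n2^{-N}$ such that
\begin{equation}\label{eq:boost}
\min_\Gamma h_n\ge(\beta-C\sqrt\theta)n-o(n),\qquad M(z),M(z')\ge-o(n).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y(p,q)$ be the supremum, over all bridges for $p,q$, of
\[
\min\Big\{\frac{\min_\Gamma h_n-\beta n+\epsilon_n}{\sqrt n},\ \ \epsilon_n+\frac1n\sum_{i=1}^nM(z_i),\ \ \epsilon_n+\frac1n\sum_{i=1}^nM(z_i')\Big\}.
\]
Lemma~\ref{lem:structure} involves at most $C2^{2dN}$ pairs $(p,q)$. So for one of them, $Y=Y(p,q)$ satisfies $\PP[Y\ge0]\ge c2^{-2dN}$.

We claim that $Y$ is $\sqrt2$-Lipschitz. For the first term in the minimum this is (W1). For the second term, the regions $B_{2^{-N}}(z_i)\times(0,2^{-N})$ are disjoint. Let $f_i$ be the restriction of $f\in L^2$ to the $i$-th region. By (W1) and the Cauchy--Schwarz inequality, adding $f$ to $W$ changes the second term by at most
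\[
\frac1n\sum_{i=1}^n\sqrt{2n}\,\|f_i\|_2\le\sqrt2\,\|f\|_2.
\]
The third term is treated in the same way, which proves the claim.

The first inequality in~\eqref{eq:conc} now gives $\EE Y\ge-C\sqrt N$. The second gives $\PP[Y>-C\sqrt N]\ge1-2^{-3dN}$, with a larger $C$. On this event there is a bridge with $\min_\Gamma h_n\ge\beta n-\epsilon_n-C\sqrt{Nn}$, for which both averages of $M$ are at least $-\epsilon_n-C\sqrt N$. Let $z$ be the best of the $z_i$ and $z'$ the best of the $z_i'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Choose $\theta$ so that $C\sqrt\theta<\beta-\alpha'$, with $C$ as in~\eqref{eq:boost}. We work on $\mathcal R_n$. Statement (i) follows from Lemma~\ref{lem:structure} with $l=N$, and (iii) follows from~\eqref{eq:R1}.

Let $\hat x,\hat y\in2^{-N}\Z^d\cap B_{3d}(0)$ satisfy $|\hat x-\hat y|\ge\frac16$. Take a similarity that maps the pair $(p,q)$ of Lemma~\ref{lem:boost} to $(\hat x,\hat y)$. Its ratio $2^{-\tau}$ lies in $[\frac23,240d]$, and it maps $\Bc_{1/10}(0)$ into $B_{57d}(0)$. We transport Lemma~\ref{lem:boost} by (W2). This shifts all levels by $\tau$, which by~\eqref{eq:R1} changes the field values by $O(\sqrt n)$. There are at most $C2^{2dN}$ pairs $(\hat x,\hat y)$. So with probability tending to $1$, for every such pair there are a path $\Gamma\subset B_{57d}(0)$ and points $z,z'\in\Gamma$, within $Cn2^{-N}$ of $\hat x$ and $\hat y$ respectively, that satisfy~\eqref{eq:boost}.

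Now let $x,y$ be as in (ii), and take for $\hat x,\hat y$ the nearest lattice points. By~\eqref{eq:R1} and~\eqref{eq:R2}, $h_N$ and $h_{N+1}$ are at least $\alpha'N-o(n)$ on the segment $[x,z]$. Therefore
\[
h_l(z)\ge\alpha'N+\beta(l-N)-o(n)\ge\alpha'l-o(n)\qquad\text{for }l\in[N,n]\cap\Z,
\]
and the same holds for $y$ and $z'$. We build the path in $\GG$ as follows.
\begin{itemize}
\item Pass from $Q$ to its parent if $\ell(Q)=N+1$, and move along cubes of level $N$ that meet $[x,z]$.
\item Descend to level $n$ through cubes that contain $z$.
\item Move along cubes of level $n$ that meet $\Gamma$, until reaching one that contains $z'$.
\item Perform the first two steps for $y$ and $z'$ in reverse.
\end{itemize}
Each vertex $V$ of this path contains a point at which $h_{\ell(V)}\ge\alpha'\ell(V)-o(n)$. Since $\ell(V)\ge\lfloor\theta n\rfloor$ and $\alpha<\alpha'$, statement (ii) follows from~\eqref{eq:R2}.
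\end{proof}

\section{Construction of paths}\label{sec:paths}

In this section, we iterate Proposition~\ref{prop:glue} and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:metric}. Section~\ref{subsec:reroute} shows how to move a path in $\GG$ off a sparse set of cubes. Section~\ref{subsec:good} constructs thick paths between neighboring good cubes, and Section~\ref{subsec:proof} assembles them.

\subsection{Avoiding bad cubes}\label{subsec:reroute}

We identify each level of $\GG$ with $\Z^d$ and measure $\ell^\infty$ distances in it in \emph{steps}. A subset of a level is \emph{connected} if it is connected in $\GG$. It is \emph{$*$-connected} if it is connected when all cubes one step apart are declared adjacent. Let $\BB$ be a set of cubes, called \emph{bad}, and let $\BB^+$ be the set of cubes that are bad or have a bad child.

\begin{definition}
Let $K\ge1$ be an integer. A cube $V$ is \emph{$K$-clear} if, in the level of $V$, every $*$-component of $\BB^+$ that comes within $10K$ steps of $V$ has fewer than $K$ elements. A \emph{$K$-anchor} of $V$ is a cube of the same level, within $K$ steps of $V$, that lies in a connected subset of this level which avoids $\BB^+$ and has diameter at least $K$ steps.
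\end{definition}

\begin{lemma}\label{lem:reroute}
\begin{enumerate}[(a)]
\item Every $K$-clear cube has a $K$-anchor.
\item Let $V,V'$ be adjacent. Assume either that $\ell(V')=\ell(V)$ and $K'=K$, or that $V'$ is a child of $V$ and $K\le K'\le2K$. Let $V'$ be $K'$-clear, let $S$ be a $K$-anchor of $V$, and let $S'$ be a $K'$-anchor of $V'$. Then $S$ is joined to $S'$ by a path in $\GG\setminus\BB$ with at least one edge, whose vertices after $S$ lie in the level of $V'$ and within $5K'$ steps of $V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following result of Kesten~\cite[Lemma 2.23]{Kes}; see also~\cite{Tim}. Let $A\subset\Z^d$ be finite and $*$-connected. Let $\partial A$ be the set of vertices that are one step from $A$ and are joined to infinity by a nearest-neighbor path avoiding $A$. Then $\partial A$ is connected.

Let $F\subset\Z^d$, and let $\pi$ be a nearest-neighbor path whose endpoints lie in connected subsets of $\Z^d\setminus F$ of diameter at least $K$. Suppose that each $*$-component $A$ of $F$ that meets $\pi$ has fewer than $K$ elements. We claim that $\pi$ can be \emph{rerouted}: some path with the same endpoints avoids $F$ and stays within $K$ steps of $\pi$. Indeed, $A$ lies in a box of diameter less than $K$, so both endpoints are joined to infinity off $A$. Hence the vertices of $\pi$ just before its first visit and just after its last visit to $A$ lie in $\partial A$. Replace the part between them by a path in $\partial A$, which is disjoint from $F$, and repeat.

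For (a), let $F$ be the union of the $*$-components of $\BB^+$ that come within $10K$ steps of $V$. Reroute the segment of $40K$ steps centered at $V$ in the first coordinate direction. The new path has a vertex with the same first coordinate as $V$. This vertex is within $K$ steps of $V$, and the part of the path near it shows that it is a $K$-anchor.

For (b), put $S_1=S$ if the levels agree. Otherwise let $S_1$ be a child of $S$. In both cases $S_1$ is within $3K'$ steps of $V'$, and it lies in a connected set of diameter at least $K'$ that avoids $\BB$. In the second case this set consists of the children of the set given for $S$. Reroute a shortest path from $S_1$ to $S'$, with $F=\BB$. If the result has no edge, step to a neighbor outside $\BB$ and back.
\end{proof}

\begin{lemma}\label{lem:peierls}
For each $r$ there is $\delta=\delta(d,r)>0$ with the following property. Suppose that $\PP[Q\in\BB]\le\delta$ for all $Q$, and that these events are independent for any family of cubes of one level that are pairwise more than $r$ steps apart. Then
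\begin{equation}\label{eq:peierls}
\PP[V\text{ is not $K$-clear}]\le2^{-3dK}\qquad\text{for all $V$ and all $K\ge1$}.
\end{equation}
\end{lemma}

\begin{proof}
There are at most $C^K$ sets of $K$ cubes that are $*$-connected and come within $10K$ steps of $V$. If such a set lies in $\BB^+$, then its elements and their children include at least $cK$ bad cubes of one level that are pairwise more than $r$ steps apart. These can be chosen in at most $C^K$ ways. So the probability is at most $C^K\delta^{cK}$, where $c$ and $C$ depend only on $d$ and $r$.
\end{proof}

\subsection{Good cubes}\label{subsec:good}

For a cube $Q$, let $\widehat Q$ be the closed ball with center $c_Q$ and radius $(C_2+2)2^{-\ell(Q)}$. Cubes that are not bad are called \emph{good}.

\begin{proposition}\label{prop:good}
Fix $\alpha<\beta$. There are a constant $C_3=C_3(\alpha,d)$, a random set $\BB$ satisfying~\eqref{eq:peierls}, and a point $x_Q$ for each good cube $Q$, with the following property. If $Q,Q'$ are adjacent good cubes and $l=\ell(Q)\le\ell(Q')$, then $x_Q$ and $x_{Q'}$ are joined by a path in $\widehat Q\cup\widehat{Q'}$ on which
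\[
h_{l,m}\ge\alpha(m-l)-C_3\qquad\text{for all integers }m\ge l.
\]
\end{proposition}

\begin{proof}
The proof has three steps.

\textbf{Step 1: Definition of the bad cubes.} Let $\delta=\delta(d,2C_2+6)$ be given by Lemma~\ref{lem:peierls}. Fix $\alpha'\in(\alpha,\beta)$, and let $n\in\mathcal N$ be large. For a cube $Q$ of level $l$, let $\mathcal A(Q)$ be the event that statements (i)--(iii) of Proposition~\ref{prop:glue} hold for the rescaled field $h_{l+a,l+b}(c_Q+2^{-l}\cdot)$. We may assume that $\PP[\mathcal A(Q)]\ge1-\delta/2$. Let $\mathcal V(Q)$ be the set of cubes $V$ with $N\le\ell(V)-l\le n$ and $|c_V-c_Q|\le C_22^{-l}$. It has at most $C2^{dn}$ elements. Define
\[
\BB_0=\{Q:\mathcal A(Q)\text{ fails}\},\qquad\BB_{g+1}=\BB_0\cup\{Q:\text{some $V\in\mathcal V(Q)$ is not $n$-clear for }\BB_g\}.
\]
These sets increase with $g$. We put $\BB=\bigcup_g\BB_g$.

Whether $V$ is $n$-clear depends only on the cubes within $11n$ steps of $V$ and their children. Since $n2^{-N}$ is small, induction on $g$ shows that $\{Q\in\BB_g\}$ depends only on $W$ in $B_{(C_2+3)2^{-l}}(c_Q)\times(0,2^{-l})$. If $\PP[Q\in\BB_g]\le\delta$ for all $Q$, then Lemma~\ref{lem:peierls} gives
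\[
\PP[Q\in\BB_{g+1}]\le\delta/2+C2^{dn}2^{-3dn}\le\delta.
\]
So $\BB$ satisfies the hypotheses of Lemma~\ref{lem:peierls}, and~\eqref{eq:peierls} holds. If $Q$ is good, then $\mathcal A(Q)$ occurs. Moreover every $V\in\mathcal V(Q)$ is $n$-clear for $\BB$, because this condition involves finitely many cubes.

\textbf{Step 2: Refining one edge.} For good $Q$, choose a point $y_Q$ as in (i) and a cube of level $\ell(Q)+N$ that contains it. Let $\sigma(Q)$ be an $n$-anchor of this cube. Then $\sigma(Q)$ is good and $\widehat{\sigma(Q)}\subset\widehat Q$. So we can define $x_Q=\lim_gc_{\sigma^g(Q)}$.

Let $Q,Q'$ be adjacent and good. Call the cube of lower level the \emph{owner} of this edge, with ties broken in a fixed way, and suppose that it is $Q$. After rescaling $Q$ to unit size, $y_Q$ and $y_{Q'}$ are seeds at distance at least $\min(1-\frac2{10},\frac{\sqrt d}4-\frac3{20})\ge\frac15$. By (ii), the cubes chosen for them are joined by a path in $\mathcal V(Q)$. Choose an $n$-anchor for each vertex of this path, using $\sigma(Q)$ and $\sigma(Q')$ at the ends, and apply Lemma~\ref{lem:reroute}(b) to each edge. We obtain a path of good cubes from $\sigma(Q)$ to $\sigma(Q')$, which we fix and call the \emph{refinement} of the edge.

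Each vertex $S$ of the refinement is within $5n$ steps of a vertex $V$ of the path given by (ii). Thus $\widehat S\subset\Bc_{n^22^{-\ell(V)}}(c_V)$, and
\begin{equation}\label{eq:succ}
N\le\ell(S)-\ell(Q)\le n,\qquad\widehat S\subset\widehat Q,\qquad h_{\ell(Q),\ell(S)}\ge\alpha(\ell(S)-\ell(Q))\ \text{ on }\widehat S.
\end{equation}

\textbf{Step 3: Passing to the limit.} Let $\Pi_0$ be the edge $(Q,Q')$, and obtain $\Pi_{g+1}$ from $\Pi_g$ by replacing each edge by its refinement. Then $\Pi_g$ is a path of good cubes from $\sigma^g(Q)$ to $\sigma^g(Q')$. Assign the time interval $[0,1]$ to $\Pi_0$, and divide the interval of each edge equally among the edges of its refinement. Let $\gamma_g$ be the resulting piecewise linear path through the centers of the cubes of $\Pi_g$.

For $s\in[0,1]$, choose nested intervals containing $s$, and let $Q_0,Q_1,\dots$ be the owners of the corresponding edges. Then $\gamma_g(s)\in\widehat{Q_g}$, and each pair $(Q_g,Q_{g+1})$ satisfies~\eqref{eq:succ}. Hence $\gamma_g$ converges uniformly to a path $\gamma$ from $x_Q$ to $x_{Q'}$, and $\gamma(s)\in\widehat{Q_g}$ for all $g$. Summing~\eqref{eq:succ} gives $h_{l,\ell(Q_g)}(\gamma(s))\ge\alpha(\ell(Q_g)-l)$. For $m$ between $\ell(Q_g)$ and $\ell(Q_{g+1})$ we apply (iii) to $Q_g$. This proves the proposition with $C_3=(2C_1+|\alpha|)n$.
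\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:metric}}\label{subsec:proof}

Let $\alpha_i=\beta-1/i$. The next lemma replaces a given path by a nearby one along which the field grows at rate $\alpha_i$ from a prescribed level on.

\begin{lemma}\label{lem:approx}
Almost surely, for all $i,R\in\mathbb N$ there is $L<\infty$ with the following property. For all continuous $\gamma:(0,1)\to B_R(0)$ and $\Lambda:(0,1)\to[L,\infty)$, there is a continuous $\gamma':(0,1)\to\R^d$ such that for each $s$, with $l=\lfloor\Lambda(s)\rfloor$,
\begin{equation}\label{eq:approx}
|\gamma'(s)-\gamma(s)|\le l^22^{-l},\qquad h_m(\gamma'(s))\ge h_l(\gamma(s))+\alpha_i(m-l)-l^{3/4}\quad\text{for all integers }m\ge l.
\end{equation}
\end{lemma}

\begin{proof}
Take $\BB$ from Proposition~\ref{prop:good} with $\alpha=\alpha_i$. By~\eqref{eq:peierls} and the Borel--Cantelli lemma, almost surely for all large $l$ the event $\mathcal R_l$ occurs and every cube of level $l$ that meets $B_l(0)$ is $l$-clear. Fix an $\ell(V)$-anchor $V^*$ of each such cube $V$.

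Choose a locally finite partition $(s_j)_{j\in\Z}$ of $(0,1)$ such that on $[s_j,s_{j+1}]$ the function $\Lambda$ varies by less than $1$ and $\gamma$ varies by less than $2^{-\Lambda(s_j)}$. Let $V_j$ be a cube of level $\lfloor\Lambda(s_j)\rfloor$ containing $\gamma(s_j)$. Then $V_j$ and $V_{j+1}$ are joined by a path in $\GG$ with between $1$ and $C$ edges that uses only their levels. If $L$ is large, Lemma~\ref{lem:reroute}(b) turns this into a path of good cubes from $V_j^*$ to $V_{j+1}^*$. Proposition~\ref{prop:good} then gives a path in $\R^d$ from $x_{V_j^*}$ to $x_{V_{j+1}^*}$. Let $\gamma'$ traverse it during $[s_j,s_{j+1}]$.

For $s$ in this interval we have $|\gamma'(s)-\gamma(s)|\le Cl2^{-l}$. Also, there is $l'$ with $|l'-l|\le1$ such that $h_{l',m}(\gamma'(s))\ge\alpha_i(m-l')-C_3$ for all $m\ge l'$. On $\mathcal R_l$ this implies~\eqref{eq:approx} once $L$ is large.
\end{proof}

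\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\alpha_c=\beta$. Part (2) is Proposition~\ref{prop:sub}. For (1), assume $\eta<1$ and take $R$ with $\gamma([0,1])\subset B_{R-1}(0)$. Let $\gamma_0=\gamma$. We obtain $\gamma_i$ from $\gamma_{i-1}$ by Lemma~\ref{lem:approx}, with parameter $\alpha_i$ and a function $\Lambda_i\ge L(i,R)$ chosen as follows. Write $l_i=\lfloor\Lambda_i\rfloor$.

We take $\Lambda_1$ tending to infinity at $0$ and $1$, with $l_1\ge10$ and $2\sup_sl_1^22^{-l_1}<\eta$. Once $\gamma_i$ is defined, \eqref{eq:approx} gives a locally bounded function $E_i$ on $(0,1)$ with
\[
h_m(\gamma_i(s))\ge\alpha_im-E_i(s)\qquad\text{for }m\ge l_i(s).
\]
We take $\Lambda_{i+1}$ so large that $l_{i+1}\ge2l_i$ and $E_i+l_{i+1}^{3/4}\le l_{i+1}/i$. Then~\eqref{eq:approx} gives
\begin{equation}\label{eq:diag}
h_m(\gamma_{i+1}(s))\ge(\beta-2/i)m\qquad\text{for }m\ge l_{i+1}(s).
\end{equation}
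Since $\sum_{j\ge i}l_j^22^{-l_j}\le2l_i^22^{-l_i}$, all the paths stay in $B_R(0)$ and converge uniformly to a path $\widetilde\gamma$. We have $|\widetilde\gamma-\gamma|\le2l_1^22^{-l_1}$, so $\widetilde\gamma$ is within $\eta$ of $\gamma$ and extends to $[0,1]$ with the same endpoints.

Fix $s\in(0,1)$. If $l_{i+1}(s)\le m\le l_{i+2}(s)$, then $|\widetilde\gamma(s)-\gamma_{i+1}(s)|\le2m^22^{-m}$. For large $m$, the event $\mathcal R_m$ and~\eqref{eq:diag} therefore give $h_m(\widetilde\gamma(s))\ge(\beta-2/i)m-C_1\sqrt{m\log m}$. Hence $\widetilde\gamma(s)\in\T_\beta$.

For $\alpha\le\beta$, it follows that $\T_\alpha$ is dense and path-connected. We get an unbounded path by joining points of $\T_\alpha$ along a ray. We get a crossing of a box by approximating a segment through its center that extends beyond the two given faces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
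By Lemma~\ref{lem:compare}, almost surely $e^{\xi\phi_n}=2^{\xi h_n+O(\sqrt n)}$ on bounded sets. We apply the preceding results to $-h$.

Lemma~\ref{lem:approx}, with constant $\Lambda$, gives a bounded path from $K_1$ to $K_2$ on which $h_n\le-\alpha_in+O(1)$ for all large $n$. Using the centers of distinct cubes of level $n$ that meet it, we get a polygonal path from $K_1$ to $K_2$ of length $O(2^{(d-1)n})$. By~\eqref{eq:R2}, $h_n\le-\alpha_in+o(n)$ on this path. Taking $i$ large gives the upper bound.

Conversely, every path from $K_1$ to $K_2$ begins with a subpath of a fixed positive diameter in a fixed bounded set. By~\eqref{eq:low}, this subpath has a point with $h_n\ge-\beta n-o(n)$. By~\eqref{eq:R2}, the same bound holds along a part of length at least $2^{-n}$. This gives the lower bound.
\end{proof}

\section{Positivity of the threshold}\label{sec:three}

In this section, we prove Theorem~\ref{thm:three}. We need the following topological fact.
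\begin{equation}\label{eq:hex}
\begin{aligned}
&\text{If closed sets $F_1,\dots,F_k\subset[0,1]^k$ cover $[0,1]^k$, then some $F_i$ contains}\\
&\text{a continuum that meets both faces $\{x_i=0\}$ and $\{x_i=1\}$.}
\end{aligned}
\end{equation}
It follows from the $k$-dimensional Hex theorem~\cite{Gale}, by coloring a fine grid and taking a Hausdorff limit.

\subsection{A subcritical family of holes}

Let $(\omega_Q)$ be independent Bernoulli variables of parameter $p$, indexed by the cubes. Let $\mathcal H_n$ be the union of the \emph{holes} $5Q$ with $\omega_Q=1$ and $1\le\ell(Q)\le n$. Let $a_n$ be the probability that $\mathcal H_n\cap[0,3]^d$ contains a path of $\ell^\infty$ diameter at least $1$. We set $a_n=0$ for $n\le0$. The following is a standard estimate for fractal percolation; compare~\cite{CCGS}.

\begin{lemma}\label{lem:holes}
There is $p=p(d)\in(0,1)$ such that $a_n\le\frac12$ for all $n$.
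\end{lemma}

\begin{proof}
With probability at least $1-Cp$, no hole of level at most $5$ meets $[0,3]^d$. On this event, suppose that there is a path as above. Take two of its points at $\ell^\infty$ distance at least $1$, and cubes $Q_1,Q_2$ of level $5$ containing them. In each $3Q_i$, the holes of levels $6,\dots,n$ contain a path of $\ell^\infty$ diameter at least $2^{-5}$. For fixed $Q_1,Q_2$, these two events are independent, and by scaling each has probability $a_{n-5}$. Hence $a_n\le Cp+Ca_{n-5}^2$ with $C\ge1$. If $4C^2p\le1$, induction gives $a_n\le2Cp\le\frac12$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

Apply~\eqref{eq:hex} to the sets $\{h_n\ge0\}$ and $\{h_n\le0\}$ in a two-dimensional unit square. By symmetry, with probability at least $\frac12$ the first set contains a continuum of diameter at least $1$. So $\beta\ge0$ in every dimension, by Lemma~\ref{lem:criterion}.

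Suppose that $d=2$ and $\beta>0$. By Theorem~\ref{thm:main}, the $\beta$-thick points of $h$ cross the unit square horizontally and those of $-h$ cross it vertically. The two paths meet, which is impossible. So $\alpha_c(2)=0$. From now on, let $d\ge3$.

\textbf{Step 1: Decomposing the field.} For a cube $Q$ of level $l\ge1$, let $G_Q$ be the white noise mass of $Q\times(2^{-l},2^{-l+1})$, normalized to have variance one. The $G_Q$ are independent. Put $\psi_Q(x)=\EE[G_Qh_l(x)]$. Then
\begin{equation}\label{eq:decomp}
h_n=\sum_{1\le\ell(Q)\le n}G_Q\psi_Q+Z_n,
\end{equation}
where $Z_n$ is a continuous field independent of $(G_Q)$. The function $\psi_Q$ is non-negative and vanishes outside the interior of $5Q$. Since $\KK(0)>0$, compactness and scaling give $c_0=c_0(d)>0$ with $\psi_Q\ge c_0$ on $Q$.

\textbf{Step 2: A coupling.} Take $p$ from Lemma~\ref{lem:holes}. Let $\Phi$ be the standard normal distribution function, and define
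\[
T(u)=\Phi^{-1}\big(p+(1-p)\Phi(u)\big).
\]
Then $T$ is continuous and $T(u)>u$ for all $u$. It maps the standard normal law to the same law conditioned to exceed $\Phi^{-1}(p)$.

Take independent standard normal variables $G_Q'$, and independent standard normal variables $G_Q''$ conditioned to be at most $\Phi^{-1}(p)$. Take these two families, $(\omega_Q)$ and $Z_n$ to be mutually independent. We may then realize $h_n$ by~\eqref{eq:decomp}, with
\[
G_Q=T(G_Q')\ \text{ if }\omega_Q=0,\qquad G_Q=G_Q''\ \text{ if }\omega_Q=1.
\]
Let $h_n'$ be defined by~\eqref{eq:decomp} with $G_Q'$ in place of $G_Q$. It has the law of $h_n$ and is independent of the holes.

Let $I=[0,1]^3\times\{0\}^{d-3}$, and let $\Sigma$ be the closed set obtained from $I$ by removing the interiors of the holes of levels $1,\dots,n$. If $\omega_Q=1$ and $1\le\ell(Q)\le n$, then $\psi_Q$ vanishes on $\Sigma$. Therefore
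\begin{equation}\label{eq:gain}
h_n(x)-h_n'(x)=\sum_{1\le\ell(Q)\le n}\big(T(G_Q')-G_Q'\big)\psi_Q(x)\qquad\text{for }x\in\Sigma,
\end{equation}
and every term of the sum is non-negative.

\textbf{Step 3: A linear gain.} Choose $A$ with $\PP[|G_Q'|>A]\le4^{-d-2}$. For a cube of level $n$, consider the $n$ cubes of levels $1,\dots,n$ that contain it. The probability that at least half of them have $|G_Q'|>A$ is at most $2^n2^{-(d+2)n}$. At most $C2^{dn}$ cubes of level $n$ meet $I$. So by~\eqref{eq:gain}, with probability at least $1-C2^{-n}$,
\begin{equation}\label{eq:gain2}
h_n\ge h_n'+\alpha n\ \text{ on }\Sigma,\qquad\text{where }\alpha:=\frac{c_0}2\min_{|u|\le A}(T(u)-u)>0.
\end{equation}

\textbf{Step 4: Duality.} The cube $I$ is covered by the closed sets $\Sigma\cap\{h_n'\ge0\}$, $\Sigma\cap\{h_n'\le0\}$ and $I\cap\mathcal H_n$. By Lemma~\ref{lem:holes}, with probability at least $\frac12$ the third set joins no pair of opposite faces. Condition on such a configuration of holes. By~\eqref{eq:hex}, one of the first two sets contains a continuum of diameter at least $1$. The conditional law of $h_n'$ is symmetric, so the first set does so with conditional probability at least $\frac12$.

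By~\eqref{eq:gain2}, with probability at least $\frac14-C2^{-n}$ there is a continuum in $I$ of diameter at least $1$ on which $h_n\ge\alpha n$. Lemma~\ref{lem:criterion} gives $\alpha_c=\beta\ge\alpha>0$.\qed

\section{The threshold in high dimensions}\label{sec:high}

In this section, we prove Theorem~\ref{thm:high}.

We begin with the upper bound. Every path in the definition of $X_n$ meets one of finitely many fixed hyperplanes $\{x_j=k/(40d)\}$. Their union has a $2^{-n}$-net in $\Bc_{1/10}(0)$ with $C2^{(d-1)n}$ points, and $\PP[h_n(x)\ge\alpha n]\le2^{-\alpha^2n/2}$ for $\alpha>0$. So if $\alpha>\sqrt{2(d-1)}$, then~\eqref{eq:R2} gives $X_n\le\alpha n+o(n)$ with probability tending to $1$. By~\eqref{eq:conc}, $\beta\le\alpha$.

For the lower bound, we deform a path in $dn$ small steps while the regularization scale decreases from $1$ to $2^{-n}$. Section~\ref{subsec:step} describes one step, and Section~\ref{subsec:mean} estimates the total gain.

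\subsection{One step of the deformation}\label{subsec:step}

From here on, the constants $C$ are universal. Since $\beta\ge0$, we may assume that $d$ is large. Put
\[
\kappa=1-4^{-1/d},\qquad m=\lceil d^{3/5}\rceil,
\]
so that $d\kappa/2=\log2+O(1/d)$. Let $p_t$ be the centered Gaussian density on $\R^d$ with covariance $t\,\mathrm{Id}$. Define the smooth field $u$ and its normalized traceless Hessian $H$ by
\[
u(s,x)=\phi*p_{s/d}(x)-\phi*p_{1/d}(0),\qquad H(s,x)=s\Big(\nabla^2u(s,x)-\frac{\Delta u(s,x)}d\,\mathrm{Id}\Big).
\]
For $|v|^2=\kappa s$, define the Taylor remainder
\[
\mathcal E(s,x,v)=u((1-\kappa)s,x+v)-u(s,x)-v\cdot\nabla u(s,x)-\frac{v^TH(s,x)v}{2s}.
\]
For a symmetric matrix $A$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$, let $g(A)=\frac1m\sum_{j=6}^{m+5}\lambda_j$. Then $g\le\lambda_6$. By the inequalities of Weyl and Hoffman--Wielandt, $g$ is $1$-Lipschitz for the operator norm and $m^{-1/2}$-Lipschitz for the Frobenius norm $\|\cdot\|_F$. The gain of one step will be at least
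\[
J(s,x):=\frac\kappa2\,g(H(s,x))-\sup_{|v|^2=\kappa s}|\mathcal E(s,x,v)|.
\]

\begin{lemma}\label{lem:step}
Let $s,\epsilon>0$, and let $\gamma:[0,1]\to\R^d$ be a path. There is a path $\gamma'$, whose endpoints are within $\sqrt{\kappa s}$ of those of $\gamma$, such that each point of $\gamma'$ has the form $x+v$ with $x\in\gamma$, $|v|^2=\kappa s$ and
\[
u((1-\kappa)s,x+v)\ge u(s,x)+J(s,x)-\epsilon.
\]
\end{lemma}

\begin{proof}
Write $H=H(s,x)$ and $\nabla u=\nabla u(s,x)$. Call $v$ \emph{admissible at $x$} if
\[
|v|^2=\kappa s,\qquad v\cdot\nabla u>-\frac\epsilon2,\qquad\frac{v^THv}{2s}>\frac\kappa2\lambda_6(H)-\frac\epsilon2.
\]
An admissible vector satisfies the required inequality. Let $\mathcal S$ be the span of six top eigenvectors of $H$. Every $z\in\mathcal S$ with $|z|^2=\kappa s$ and $z\perp\nabla u$ is admissible, so admissible vectors exist.

Given admissible $v$ and $v'$, we can choose such a $z$ orthogonal to the five vectors $\nabla u,v,Hv,v',Hv'$. Then $v\cos t+z\sin t$ and $v'\cos t+z\sin t$ are admissible for $t\in[0,\pi/2]$. So the admissible vectors at $x$ form a path-connected set.

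For fixed $v$, admissibility is an open condition on $x$. By compactness, we can cut $\gamma$ into finitely many arcs, each having a vector that is admissible at all of its points. Translate each arc by its vector. At each cut point, interpolate between the two vectors through admissible ones.
\end{proof}

\subsection{Mean and concentration of the gain}\label{subsec:mean}

Call $\sigma(r,\zeta)=\int f(x)e^{ir\zeta\cdot x}dx$ the \emph{symbol} of $(\phi,f)$, and write $\|\sigma\|_r=(\mathbf E|\sigma(r,\zeta)|^2)^{1/2}$. By~\eqref{eq:spec}, the variance is $\int_0^\infty\|\sigma\|_r^2\,dr/r$. We use two facts about $\zeta$. For a unit vector $e$, the even moments of $\zeta\cdot e$ are at most those of a standard normal variable. For a traceless symmetric matrix $A$, we have $\mathbf E(\zeta^TA\zeta)^2=\frac{2d}{d+2}\|A\|_F^2$. Let $\chi(y)=ye^{-y/8}$.

For such $A$, the symbol of $\tr(AH(s,x))$ is $-sr^2(\zeta^TA\zeta)e^{ir\zeta\cdot x-sr^2/2}$. Hence
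\begin{equation}\label{eq:symH}
\|\sigma\|_r\le C\|A\|_F\,\chi(sr^2)\qquad\text{and}\qquad\Var\tr(AH(s,x))=\frac d{d+2}\|A\|_F^2.
\end{equation}
With $a=\kappa sr^2/2$ and $b=r\zeta\cdot v$, the symbol of $\mathcal E(s,x,v)$ is
\[
e^{ir\zeta\cdot x-sr^2/2}\big(e^{a+ib}-1-ib+b^2/2-a\big).
\]
The bracket equals $(e^a-1-a)e^{ib}+a(e^{ib}-1)+(e^{ib}-1-ib+b^2/2)$. Its modulus is at most $a^2e^a+a|b|+|b|^3$. So this symbol satisfies
\begin{equation}\label{eq:symE}
\|\sigma\|_r\le C\kappa^{3/2}\chi(sr^2).
\end{equation}
Differentiating the symbols also shows that $\mathcal E(1,x,v)$ and $e^TH(1,x)e$, for $|e|=1$, are $C$-Lipschitz in $(x,v)$ and $(x,e)$ as maps into $L^2(\PP)$.

The later steps will move the path further, so we take the worst gain over a ball:
\[
J_*(s,x):=\inf\big\{J(s,y):|y-x|\le3\sqrt{s/\kappa}\big\}.
\]

\begin{lemma}\label{lem:mean}
For all $s$ and $x$, we have $\EE J_*(s,x)\ge\frac\kappa2(\sqrt{2d}-Cd^{1/4})$.
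\end{lemma}

\begin{proof}
By scaling and translation, we may take $s=1$ and $x=0$. The ball then has radius at most $3\sqrt d$.

\textbf{Step 1: A single point.} Let $\mathsf G$ be a $d\times d$ GOE matrix with off-diagonal variance $1$. By~\eqref{eq:symH}, $H(1,y)$ has the law of $\sqrt{d/(2d+4)}$ times the traceless part of $\mathsf G$. Hence $\EE g(H(1,y))=\sqrt{d/(2d+4)}\,\EE g(\mathsf G)$.

The eigenvalues of $\mathsf G$ have the same law as those of a symmetric tridiagonal matrix with independent entries~\cite{DE}. Its diagonal entries are $N(0,2)$, and its off-diagonal entries are chi variables with $d-1,\dots,1$ degrees of freedom. Consider its upper left $k\times k$ block, with $k=\lceil d^{11/15}\rceil$. This block differs from $\sqrt d$ times the adjacency matrix of a path on $k$ vertices by a tridiagonal matrix of expected operator norm at most $C(k/\sqrt d+\sqrt{\log d})$. The adjacency matrix has eigenvalues $2\cos\frac{\pi j}{k+1}$. By interlacing,
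\[
\EE g(\mathsf G)\ge\EE\lambda_{m+5}(\mathsf G)\ge2\sqrt d-C\sqrt d\,(m/k)^2-Ck/\sqrt d\ge2\sqrt d-Cd^{7/30}.
\]
Thus $\EE g(H(1,y))\ge\sqrt{2d}-Cd^{7/30}$.

\textbf{Step 2: The whole ball.} Consider a centered Gaussian process indexed by a subset of a ball of radius $10d$ in $\R^{3d}$. Suppose that it is $C$-Lipschitz into $L^2(\PP)$, and that its standard deviations are at most $\varsigma$, where $\varsigma\ge d^{-2}$. By Dudley's inequality, the expected supremum of its absolute value is at most $C\varsigma\sqrt{d\log d}$. By~\eqref{eq:symE}, this gives
\[
\EE\sup_{y,v}|\mathcal E(1,y,v)|\le C\kappa^{3/2}\sqrt{d\log d}\le C\kappa\sqrt{\log d}.
\]
Applied to $e^T(H(1,y)-H(1,y'))e$ with $|y-y'|\le1/d$, it gives $\EE\sup|g(H(1,y))-g(H(1,y'))|\le C$, where the supremum is over such pairs in the ball.

Finally, the ball has a $1/d$-net with at most $e^{Cd\log d}$ points. By~\eqref{eq:symH}, each $g(H(1,y))$ is an $m^{-1/2}$-Lipschitz function of $W$. So by~\eqref{eq:conc}, the expected minimum over the net is at least $\EE g(H(1,0))-C\sqrt{d\log d/m}$. Since $\sqrt{d\log d/m}\le Cd^{1/4}$, the lemma follows.
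\end{proof}

Let $s_i=(1-\kappa)^i$, so that $s_{dn}=4^{-n}$. Put $F_n(x)=\sum_{i=0}^{dn-1}J_*(s_i,x)$.

\begin{lemma}\label{lem:sum}
For all $n\ge1$ and all $x$,
\[
\PP\big[F_n(x)\le(\sqrt{2d}-Cd^{1/4})\,n\log2\big]\le2^{-2dn}.
\]
\end{lemma}

\begin{proof}
Adding $f\in L^2$ to $W$ changes $J_*(s_i,x)$ by at most the supremum of the changes of the linear functionals
\[
L_i=\frac\kappa{2\sqrt m}\tr(AH(s_i,y))\pm\mathcal E(s_i,y',v),
\]
where $A$ is traceless and symmetric, $\|A\|_F=1$, and $y,y',v$ vary. The change of a linear functional is at most $\|f\|_2$ times its standard deviation. So $F_n(x)$ is Lipschitz, with constant at most the largest standard deviation of a sum $\sum_iL_i$.

By~\eqref{eq:symH}, \eqref{eq:symE} and $\kappa\le1/m$, the symbol of such a sum satisfies
\[
\|\sigma\|_r\le Cm^{-1/2}\,\Xi(r),\qquad\text{where }\Xi(r):=\kappa\sum_{i=0}^{dn-1}\chi(s_ir^2).
\]
Comparison with $\int_0^\infty\chi(y)\,dy/y$ gives $\Xi\le C$. Moreover $\int_0^\infty\Xi(r)\,dr/r=4\kappa dn\le Cn$. Hence $F_n(x)$ is $C\sqrt{n/m}$-Lipschitz. By Lemma~\ref{lem:mean}, $\EE F_n(x)\ge(\sqrt{2d}-Cd^{1/4})n\log2$. Apply~\eqref{eq:conc} with $t=Cn\sqrt{d/m}\le Cnd^{1/5}$.
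\end{proof}

\subsection{Proof of Theorem~\ref{thm:high}}

Let $\mathcal X$ be a $2^{-n}$-net of $\Bc_{5/\sqrt\kappa}(0)$ with $O(2^{dn})$ points. In this subsection the constants in $O(\cdot)$ may depend on $d$. By Lemma~\ref{lem:sum}, with probability tending to $1$,
\begin{equation}\label{eq:net}
F_n(x)\ge(\sqrt{2d}-Cd^{1/4})\,n\log2\qquad\text{for all }x\in\mathcal X.
\end{equation}

Let $\gamma_0$ be a segment of length $5/\sqrt\kappa$ centered at the origin. Obtain $\gamma_{i+1}$ from $\gamma_i$ by Lemma~\ref{lem:step}, with $s=s_i$ and $\epsilon=1/(dn)$. The total displacement from step $i$ on is at most
\[
\sum_{j\ge i}\sqrt{\kappa s_j}=\frac{\sqrt{\kappa s_i}}{1-\sqrt{1-\kappa}}\le2\sqrt{s_i/\kappa}.
\]
So $\gamma_{dn}$ lies in $\Bc_{5/\sqrt\kappa}(0)$ and has diameter at least $1$.

Let $w\in\gamma_{dn}$, and let $x\in\mathcal X$ be within $2^{-n}$ of $w$. Tracing the construction backwards gives points $x_i\in\gamma_i$ with $x_{dn}=w$ and $|x_i-x|\le3\sqrt{s_i/\kappa}$, such that
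\[
u(4^{-n},w)\ge u(1,x_0)+\sum_{i=0}^{dn-1}J(s_i,x_i)-1\ge u(1,x_0)+F_n(x)-1.
\]
The field $u(1,\cdot)$ is bounded on the ball. Lemma~\ref{lem:compare} with $\rho=p_{1/d}$ shows that almost surely $u(4^{-n},\cdot)=(\log2)h_n+O(\sqrt n)$ on the ball. Together with~\eqref{eq:net}, this gives $h_n\ge(\sqrt{2d}-Cd^{1/4}-1)n$ on $\gamma_{dn}$, with probability tending to $1$. Lemma~\ref{lem:criterion} completes the proof.\qed

\section{Open problems}\label{sec:open}

\subsubsection*{The value of the threshold}

We have identified $\alpha_c(d)$ with the growth rate $\beta$ of a crossing height, but this gives no formula for it. The lower bound from Section~\ref{sec:three} is very small, and we did not optimize the exponent $1/4$ in Theorem~\ref{thm:high}.

\begin{prob}
Find $\alpha_c(3)$. What is the order of $\sqrt{2d}-\alpha_c(d)$ as $d\to\infty$?
\end{prob}

\subsubsection*{Surfaces of thick points}

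The existence of higher-dimensional surfaces in $\T_\alpha$ was raised in~\cite[Problem 5.6]{DGZ}. For paths, Theorem~\ref{thm:three} says that the threshold is positive exactly when the ambient dimension exceeds twice the dimension of a path.

\begin{prob}
Is it true that $\T_\alpha$ contains a $k$-dimensional topological disk for some $\alpha>0$ if and only if $d>2k$?
\end{prob}

\subsubsection*{The branching random walk}

Section~\ref{sec:glue} uses invariance under all similarities, so it does not apply to the branching random walk studied in~\cite{DGZ}.

\begin{prob}
Are the thresholds for non-singleton components and for unbounded paths equal for the thick points of the branching random walk?
\end{prob}

\end{document}
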